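# Ergodicity of the 2D Euler equations with a slowly growing dissipation and a degenerate noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Euler equations on $\mathbb T^2$ with a nonlocal dissipation whose symbol tends to infinity, however slowly, and a white noise that may act on only four Fourier modes. We prove that there is exactly one invariant measure on flows of bounded vorticity, and that it attracts every solution faster than any power of time. For the dissipation $(-\Delta)^{\alpha/2}$, $0<\alpha<2$, the convergence is exponential. The estimates are uniform under the addition of a small viscosity. The invariant measure is carried by smooth fields, and its finite-dimensional projections have densities. The proof localizes on trajectories along which the time integral of the Lipschitz norm grows at most linearly. A new Lyapunov function for a logarithmic modulus of continuity of the vorticity shows that these trajectories are typical.

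**Keywords:** stochastic Euler equations, weak dissipation, invariant measure, Hörmander condition

## 1 Introduction and Main results

### 1.1 Introduction

The subject of this paper is the statistical equilibrium of
$$
du+(u\cdot\nabla u+\nabla p+\Lambda u-\nu\Delta u)\,dt=\sum_{j=1}^d g_j\,dW^j,\qquad \operatorname{div}u=0, \tag{1.1}
$$
on $\mathbb T^2=\mathbb R^2/2\pi\mathbb Z^2$. The $g_j$ are smooth vector fields, the $W^j$ are independent Brownian motions, and $\nu\in[0,1]$. Our main interest is $\nu=0$. The operator $\Lambda$ is a Fourier multiplier with symbol $m(k)$, such as $|k|^\alpha$, $\log(1+|k|^2)$ or an iterated logarithm.

In two-dimensional turbulence, energy is injected at a few large scales, and the statistics are expected to forget the initial state even when the dissipation is very weak. For the Navier–Stokes equations, Hairer and Mattingly [8, 9] proved that four forced modes give unique ergodicity and exponential mixing at each fixed viscosity.

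Much less is known when the Laplacian is absent. Constantin, Glatt-Holtz and Vicol [4] proved unique ergodicity for $\Lambda=(-\Delta)^{\alpha/2}$ with any $\alpha>0$; see also the coupling approaches in [3, 7]. In their theorem the noise must excite all modes in a ball whose radius depends on the dissipation and on the size of the noise. For constant $m$, Bessaih and Ferrario [2] constructed invariant measures, and Bai, Feng and Zhao [1] proved mixing for large friction and bounded noise.

To our knowledge, two questions have remained open. Does a fixed finite set of modes suffice for every $\alpha>0$? Does uniqueness hold, with any noise, when $m$ is unbounded but grows more slowly than every power? We answer both affirmatively, with four modes and with rates.

The theory of [8, 10] requires moments of the derivatives of the flow. Here the natural bound on the Jacobian is $\exp\int_0^t\|\nabla u\|_{L^\infty}ds$, and for slowly growing $m$ we have no moment of this quantity. Peng and Su [20] met the same obstruction for viscous scalar conservation laws. Developing an idea of [21], they cut off the trajectories on which the exponent grows faster than $\Upsilon t$. On the remaining ones they used a qualitative non-degeneracy of the Malliavin matrix, made uniform by compactness, to produce a contraction stronger than $e^{-\Upsilon t}$. We take this localization from them. Three difficulties arise in applying it to (1.1).

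1. **The exponent is not controlled by an energy.** The usual estimate for $y=\log\|u\|_{H^3}$ has the form $y'\lesssim\|\omega\|_{L^\infty}y-m(e^y)$, where $\omega$ is the vorticity. It gives no long-time bound when $m$ is sub-logarithmic. We use instead a logarithmic modulus of continuity of $\omega$. Its growth rate is only $C\|\omega\|_{L^\infty}$, while $\Lambda$ acts on it as an arbitrarily large friction, up to a smooth source. Proposition 2.3 turns this into a Lyapunov function and is the main new estimate.

2. **We have no moments of higher Sobolev norms.** The bracket argument needs a smooth solution. We show that the solution lies in a fixed ball of $H^s$ for most of the time, and this is enough.

3. **There is no parabolic smoothing.** If $m(k)=o(\log|k|)$, then $e^{-t\Lambda}$ gains no derivative, and two solutions of bounded vorticity satisfy no known Lipschitz stability estimate. We therefore compare each of them with a third, smooth solution started from rest, and restart the latter whenever the comparison fails.

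Several ingredients come from earlier work. The propagation of Dini and logarithmic moduli by the Euler flow is in [12, 6]. Maximum principles for finite differences were used in [11, 5]. Section 3 is a qualitative form of the argument of Mattingly and Pardoux [19]. The use of a dense range to shift the noise inside a coupling is due to Kuksin, Nersesyan and Shirikyan [13], and the alternation of waiting and coupling is classical [14].

Liu, Lu and Shi [16] recently gave a general polynomial mixing criterion for Gaussian noise, and our Section 4 is close to it in spirit. Their criterion assumes moment bounds on the logarithmic amplification between arbitrary pairs of solutions, which are not available here. For other recent results on fluids with degenerate white noise, see [15, 17].

### 1.2 Main results

Let $H$ be the space of mean-zero, divergence-free $L^2$ vector fields, with norm $\|\cdot\|$ and Leray projection $\Pi$. Put
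$$
B(u,v)=\Pi(u\cdot\nabla v),\qquad \widetilde B(u,v)=B(u,v)+B(v,u),\qquad \Lambda_\nu=\Lambda-\nu\Delta .
$$
We assume $g_j\in H\cap C^\infty$ and write $Qz=\sum_jz_jg_j$ for $z\in\mathbb R^d$. Then (1.1) becomes
$$
du+(B(u,u)+\Lambda_\nu u)\,dt=Q\,dW. \tag{1.2}
$$

**Condition 1.1 (Dissipation).** For $k\neq0$,
$$
m(k)=\gamma+\int_{\mathbb T^2}(1-\cos k\cdot y)\,\kappa(y)\,dy .
$$
Here $\gamma>0$, and $\kappa\ge0$ is even and continuous on $\mathbb T^2\setminus\{0\}$, with $\int|y|^2\kappa<\infty$ and $\int\kappa=\infty$.

We speak of the *fractional case* if, in addition, $m(k)\ge c|k|^\alpha$ for some $c,\alpha>0$.

**Condition 1.2 (Hörmander type condition).** Let $E_0=\operatorname{span}\{g_j\}$ and
$$E_{n+1}=E_n+\operatorname{span}\{\widetilde B(g_j,b):1\le j\le d,\ b\in E_n\}.$$
Then $\bigcup_nE_n$ is dense in $H$.

Both conditions are assumed throughout. The second does not involve $\Lambda$, $\nu$ or the amplitudes of the $g_j$.

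#### 1.2.1 The first main result

The phase space is the Yudovich class $\mathcal Y=\bigcup_r\mathcal Y_r$, where $\mathcal Y_r=\{u\in H:\|\operatorname{curl}u\|_{L^\infty}\le r\}$. It carries the topology of $H$, in which each $\mathcal Y_r$ is compact. A *solution* on $[0,T]$ is a function $u\in C([0,T];H)$ with values in some $\mathcal Y_r$ that satisfies the time-integrated form of (1.2) in distributions.

**Proposition 1.3.** For $u_0\in\mathcal Y$, $\nu\in[0,1]$ and any continuous path $W$ with $W(0)=0$, there is a unique global solution $u_t=\Phi^\nu_t(u_0,W)$. Moreover:

(a) If $u_0\in H^s$ for an integer $s\ge3$, then $\sup_{t\le T}\|u_t\|_{H^s}$ is bounded in terms of $s$, $T$, $\|u_0\|_{H^s}$ and $\sup_{[0,T]}|W|$.

(b) For each $r$, the map $(u_0,W,\nu)\mapsto u\in C([0,T];H)$ is continuous on $u_0\in\mathcal Y_r$, with the uniform topology on $W$.

Let $P_t^\nu f(u_0)=\mathbb Ef(\Phi^\nu_t(u_0,W))$ be the corresponding Markov semigroup.

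**Theorem 1.4.** For each $\nu\in[0,1]$, the semigroup $P^\nu_t$ has a unique invariant probability measure $\mu_\nu$ on $\mathcal Y$. The following hold for every 1-Lipschitz $f:H\to[-1,1]$, every $u\in\mathcal Y$ and every $t\ge0$, with constants independent of $\nu$.

(i) For every $p\ge1$,
$$\Big|P^\nu_tf(u)-\int f\,d\mu_\nu\Big|\le C_p(1+\|u\|)(1+t)^{-p}.$$

(ii) In the fractional case, the right side can be replaced by $C(1+\|u\|)e^{-ct}$.

(iii) $\mu_\nu\to\mu_0$ weakly as $\nu\to0$.

The theorem rests on two propositions, proved in Sections 4 and 5. A *coupling* is a pair of sequences $(u_n'),(u_n'')$, each of which is a Markov chain with kernel $P_1^\nu$ relative to a common filtration. All our couplings depend measurably on the initial pair.

**Proposition 1.5.** Let $p\ge2$. There are $\delta\in(0,1)$ and $C$, independent of $\nu$, with the following property. For $u_0',u_0''\in\mathcal Y$ of norm at most $\delta$, there are a coupling and a stopping time $\sigma\in\{1,2,\dots,\infty\}$ such that
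$$
\|u_n'-u_n''\|\le e^{-n}\ \text{ for }n<\sigma,\qquad \mathbb P(\sigma<\infty)\le\tfrac12,\qquad \mathbb P(\sigma=n)\le Cn^{-p}.
$$
In the fractional case, the last bound can be replaced by $Ce^{-cn}$.

**Proposition 1.6 (Irreducibility).** Let $u',u''$ be solutions driven by the same Brownian motion. For $\delta>0$, let $\tau$ be the first integer $n\ge0$ with $\|u'_n\|,\|u''_n\|\le\delta$. Then
$$\mathbb Ee^{c\tau}\le C(1+\|u_0'\|+\|u_0''\|),$$
where $c,C>0$ depend on $\delta$ but not on $\nu$.

*Proof of Theorem 1.4.* Itô's formula and $m\ge\gamma$ give
$$
\mathbb E\|u_t\|^2\le e^{-2\gamma t}\|u_0\|^2+C. \tag{1.3}
$$
Appendix A provides an invariant measure $\mu_\nu$ with $\int\|u\|^2d\mu_\nu\le C$.

Fix $p$, and take $\delta$ from Proposition 1.5 with exponent $2p+4$. Starting from any $u_0',u_0''\in\mathcal Y$, use the same noise until the time $T_1$ of Proposition 1.6. Then run the coupling of Proposition 1.5; we call this an *attempt*. If it fails after $\sigma<\infty$ steps, use the same noise for the further $\tau$ steps needed to return to the $\delta$-ball, and begin a new attempt.

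Condition on the past at the start of an attempt, and count time from there. By Proposition 1.6, the Cauchy–Schwarz inequality and (1.3),
$$
\mathbb E[(\sigma+\tau)^p;\sigma<\infty]\le C\sum_nn^p\,\mathbb E[1+\|u_n'\|+\|u_n''\|;\sigma=n]\le C\sum_nn^p\,\mathbb P(\sigma=n)^{1/2}\le C .
$$
Each attempt fails with conditional probability at most $1/2$, so some attempt never fails. Let $S$ be its starting time. Minkowski's inequality gives
$$\|S-T_1\|_{L^p(\mathbb P)}\le\sum_{i\ge0}(C2^{-i})^{1/p}.$$
Hence $\mathbb ES^p\le C(1+\|u_0'\|+\|u_0''\|)$.

In the fractional case, the same computation gives $\mathbb E[e^{c(\sigma+\tau)};\sigma<\infty]\le C$ for small $c$. By Hölder's inequality, the bound becomes $3/4$ after decreasing $c$. Therefore $\mathbb Ee^{cS}\le\mathbb Ee^{cT_1}\sum_{i\ge0}(3/4)^i$.

Since $\|u_n'-u_n''\|\le e^{-(n-S)}$ for $n\ge S$,
$$
|P^\nu_nf(u_0')-P^\nu_nf(u_0'')|\le2\,\mathbb P(S>n/2)+e^{-n/2}.
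$$
Take $n=\lfloor t\rfloor$ and integrate against $P^\nu_{t-n}(u,du_0')\,\mu_\nu(du_0'')$. With (1.3), this proves (i) and (ii). Integrating $P_t^\nu f$ against any invariant measure and using dominated convergence gives uniqueness.

Finally, by (i),
$$\Big|\int f\,d\mu_\nu-\int f\,d\mu_0\Big|\le C(1+t)^{-1}+|P^\nu_tf(0)-P^0_tf(0)|.$$
For fixed $t$, the last term tends to zero with $\nu$ by Proposition 1.3(b). This proves (iii). ∎

The next corollary is proved in Appendix B.

**Corollary 1.7.** Let $d=4$, and let the vorticities of the $g_j$ be nonzero multiples of
$$\cos x_1,\quad\sin x_1,\quad\cos(x_1+x_2),\quad\sin(x_1+x_2).$$
Let $\Lambda$ be any positive multiple of $(-\Delta)^{\alpha/2}$ with $0<\alpha<2$, of $\log(1-\Delta)$, or of an iterated logarithm $\log(1+\log(1+\cdots+\log(1-\Delta)\cdots))$. Then Theorem 1.4 applies, with an exponential rate in the first case.

**Remark 1.8.** The proof needs $m$ to be unbounded, so it does not cover pure friction. Outside the fractional case we do not claim an exponential rate.

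#### 1.2.2 The second main result

**Theorem 1.9.** For every $\nu\in[0,1]$, $\mu_\nu(C^\infty)=1$. The orthogonal projection of $\mu_\nu$ onto any finite-dimensional subspace of $H$ is absolutely continuous with respect to Lebesgue measure.

*Proof.* We use the notation of Section 2. Let $u$ be the solution started from $0$, and fix $s\ge3$ and $\vartheta>0$. By Proposition 2.4, for some $R$ the Cesàro means of $\mathbb P(\|u_n\|_s\le R)$ have lower limit at least $1-\vartheta$. Closed balls of $H^s$ are closed in $H$, and the law of $u_n$ tends to $\mu_\nu$. Hence $\mu_\nu(\|u\|_s\le R)\ge1-\vartheta$, which proves the first claim.

Let $\pi$ be an orthogonal projection of rank $N$. By invariance, it suffices to show that $\pi\Phi^\nu_1(u_0,W)$ has a density for each $u_0\in H^3$. Fix a countable dense subset of the Cameron–Martin space $\mathcal H$. By Proposition 3.1, for almost every $W$ this subset contains $h_1,\dots,h_N$ such that the vectors $\pi\mathcal Ah_i$ are linearly independent.

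For a fixed linearly independent tuple, write $W=W^\perp+\sum_it_ih_i$, where $t$ is a non-degenerate Gaussian vector independent of $W^\perp$. The map $t\mapsto\pi\Phi^\nu_1(u_0,W^\perp+\sum_it_ih_i)$ is locally Lipschitz by (2.9). Its partial derivatives are $\pi\mathcal Ah_i$, by Lemma 2.5. By the area formula, the preimage of a null set meets the set where the Jacobian determinant is nonzero in a null set. Fubini's theorem and a countable union over tuples finish the proof. ∎

### 1.3 Organization of the paper

Section 2 contains the a priori estimates, the well-posedness and the linearization. Section 3 proves the non-degeneracy of the Malliavin matrix. Section 4 carries out the localization and proves Proposition 1.5, and Section 5 proves irreducibility. The appendices treat the existence of an invariant measure and Corollary 1.7.

## 2 Preliminaries

### 2.1 Notation

We write $\|u\|_s=\|(-\Delta)^{s/2}u\|$, with inner product $\langle\cdot,\cdot\rangle_s$. For a solution $u$, put
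$$\omega=\operatorname{curl}u,\qquad L_t=\|\nabla u_t\|_{L^\infty}.$$
Constants may depend on $\gamma$, $\kappa$ and the $g_j$, but never on $\nu$. The notation $dX\le b\,dt+dM$ means that $X$ is an Itô process with local martingale part $M$ and drift at most $b$.

For $y\in\mathbb T^2\setminus\{0\}$, set
$$|y|_*=\big(\sin^2\tfrac{y_1}2+\sin^2\tfrac{y_2}2\big)^{1/2},\qquad \ell(y)=\log(4/|y|_*)>1.$$
Thus $\ell$ is smooth away from $0$ and $|\nabla\ell|\le C/|y|_*$. Define
$$
[f]=\sup_{x,\ y\ne0}\ell(y)^2\,|f(x+y)-f(x)| .
$$
The Biot–Savart law gives the classical bounds
$$
|u(x+y)-u(x)|\le C\|\omega\|_{L^\infty}|y|_*\ell(y),\qquad \|u\|_{C^{1/2}}\le C\|\omega\|_{L^4},\qquad \|\nabla u\|_{L^\infty}\le C[\omega]. \tag{2.1}
$$
The last holds because $|y|_*^{-2}\ell(y)^{-2}$ is integrable. We also use the standard estimate [18]
$$
|\langle B(u,u),u\rangle_s|\le C_s\|\nabla u\|_{L^\infty}\|u\|_s^2,\qquad s=3,4,\dots \tag{2.2}
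$$

By Condition 1.1, $m(k)\le C|k|^2$. Since $\int\kappa=\infty$, there are smooth even functions $0\le\rho\le\kappa$ with arbitrarily large integral. For any such $\rho$,
$$
\Lambda_\nu f=\Gamma f+\Lambda'f-\rho*f,\qquad \Gamma=\gamma+\int\rho, \tag{2.3}
$$
where
$$\Lambda'f(x)=-\nu\Delta f(x)+\tfrac12\int\big(2f(x)-f(x+y)-f(x-y)\big)(\kappa-\rho)(y)\,dy .$$
The operator $\Lambda'$ commutes with translations, and $\Lambda'f\ge0$ at a maximum point of $f$. Applied with $\nu=0$, (2.3) gives $\liminf_{|k|\to\infty}m(k)\ge\Gamma$. Hence $m(k)\to\infty$.

### 2.2 A priori estimates of the solutions

Except in Lemma 2.2, $u$ denotes in this subsection the solution with $u_0=0$. It is smooth in $x$ by Proposition 1.3(a).

**Lemma 2.1.** For even $q\ge4$ and integer $s\ge3$, put
$$
A_q=(1+\|\omega\|_{L^q}^q)^{2/q},\qquad Y_s=\log(1+\|u\|_s^2),\qquad D_s=\frac{2\langle\Lambda u,u\rangle_s}{1+\|u\|_s^2}.
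$$
Then, with $C_s\ge1$,
$$
dA_q\le(C_q-2\gamma A_q)\,dt+dM,\qquad d\langle M\rangle\le C_qA_q\,dt, \tag{2.4}
$$
$$
dY_s\le\big(C_s(1+L)-D_s\big)\,dt+dM',\qquad d\langle M'\rangle\le C_s\,dt . \tag{2.5}
$$

*Proof.* Let $I=\|\omega\|_{L^q}^q$. The transport term does not contribute to $dI$. Symmetrizing the kernel gives $\int\omega^{q-1}\Lambda_\nu\omega\ge\gamma I$. Thus $I$ has drift at most $-q\gamma I+CI^{1-2/q}$ and quadratic variation rate at most $CI^{2-2/q}$. Composing with the concave function $(1+I)^{2/q}$ gives (2.4).

Similarly, (2.5) follows from Itô's formula for $\|u\|_s^2$, estimate (2.2) and the concavity of the logarithm. ∎

**Lemma 2.2.** Let $u$ be a smooth divergence-free field with vorticity $\omega$. Let $\theta$ be smooth in $x$ and $C^1$ in $t$, with
$$\partial_t\theta+u\cdot\nabla\theta+\Lambda_\nu\theta=F.$$
There is an absolute constant $C_0$ such that, for every $\rho$ as in (2.3) and almost every $t$,
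$$
\frac d{dt}\|\theta\|_{L^\infty}\le-\gamma\|\theta\|_{L^\infty}+\|F\|_{L^\infty},\qquad
\frac d{dt}[\theta]\le(C_0\|\omega\|_{L^\infty}-\Gamma)[\theta]+[F]+[\rho*\theta].
$$

*Proof.* For the first inequality, evaluate the equation at an extremum of $\theta$ and use (2.3) with $\rho=0$.

For the second, write $\delta_yf(x)=f(x+y)-f(x)$ and $\Theta(x,y)=\delta_y\theta(x)$. By (2.3),
$$
\partial_t\Theta+u(x)\cdot\nabla_x\Theta+\delta_yu\cdot\nabla_y\Theta+\Lambda'_x\Theta+\Gamma\Theta=\delta_y(F+\rho*\theta).
$$
The functions $\ell^2\Theta$ and $\ell^2\partial_t\Theta$ extend continuously by zero to $y=0$. Also $[\theta]=\max\ell^2\Theta$, because $\Theta(x+y,-y)=-\Theta(x,y)$. So $[\theta]$ is locally Lipschitz in $t$. For almost every $t$, its derivative equals $\ell^2\partial_t\Theta$ at a maximum point, which we can choose with $y\ne0$.

At that point,
$$\nabla_x\Theta=0,\qquad\Lambda'_x\Theta\ge0,\qquad\nabla_y\Theta=-2\Theta\,\nabla\ell/\ell.$$
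The first bound in (2.1) then gives $\ell^2|\delta_yu\cdot\nabla_y\Theta|\le C_0\|\omega\|_{L^\infty}[\theta]$. ∎

**Proposition 2.3.** For every $p\ge1$ there are $\Upsilon,C>0$ such that
$$
\sup_{t\ge0}\mathbb EL_t^p\le C,\qquad \mathbb P\Big(\int_0^nL_t\,dt>\Upsilon n\Big)\le Cn^{-p}\quad(n\ge1).
$$
In the fractional case, the last bound can be replaced by $Ce^{-cn}$.

*Proof.* **Step 1: two majorants.** We will choose parameters $\varepsilon\in(0,1]$, $\lambda\ge1$, $\rho$ and $R\ge1$, in this order. The constants $C_1,C_2$ below depend on none of them.

Let $dz=-\lambda z\,dt+dW$ with $z_0=0$, and put $A=A_4$ and $a=A^{1/2}\ge1$. The function $\theta=\omega-\operatorname{curl}Qz$ satisfies the equation of Lemma 2.2 with
$$
F=-u\cdot\nabla\operatorname{curl}Qz+(\lambda-\Lambda_\nu)\operatorname{curl}Qz .
$$
By (2.1),
$$\|F\|_{L^\infty}+[F]\le C_1(\lambda+a)|z|,\qquad\|\operatorname{curl}Qz\|_{L^\infty}\le C_1|z|,\qquad[\rho*\theta]\le C_\rho(a+|z|).$$
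Set $G=C_1(\lambda+a)|z|+C_\rho(a+|z|)$. Define $X,N\ge0$ by $X_0=N_0=0$ and
$$
X'=-\gamma X+C_1(\lambda+a)|z|,\qquad N'=(C_0X+C_0C_1|z|-\Gamma)N+G .
$$
Lemma 2.2 gives first $\|\omega\|_{L^\infty}\le X+C_1|z|$ and then $[\theta]\le N$. Hence $L\le C(N+|z|)$ by (2.1).

**Step 2: the Lyapunov function.** Let $K=(C_0+1)/\gamma$ and
$$
V=(R+N)\exp\big(KX+\varepsilon A+\varepsilon|z|^2\big).
$$
The choice of $K$ makes the decay of $KX$ absorb the term $C_0X$ in the growth rate of $N$. Let $U$ be the martingale part of $\log V$. By (2.4), $d\langle U\rangle\le C_2\varepsilon^2(A+|z|^2)\,dt$. For $1\le r\le3p$, Itô's formula gives $dV^r\le rV^r(b\,dt+dU)$, where
$$
b=-\frac{\Gamma N}{R+N}-X-2\varepsilon\gamma A-2\varepsilon\lambda|z|^2+C_2(1+\lambda|z|+a|z|)+3pC_2\varepsilon^2(A+|z|^2)+\frac GR .
$$
Choose $\varepsilon$ with $3pC_2\varepsilon\le\frac12\min(\gamma,1)$, and then $\lambda\ge C_2^2/(\varepsilon^2\gamma)$. Young's inequality gives
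$$
C_2a|z|\le\tfrac12\varepsilon\gamma A+\tfrac12\varepsilon\lambda|z|^2,\qquad C_2\lambda|z|\le\tfrac12\varepsilon\lambda|z|^2+\frac{C_2^2\lambda}{2\varepsilon}.
$$
The number $\bar C=C_2+C_2^2\lambda/(2\varepsilon)$ does not depend on $\rho$ or $R$. We may therefore choose $\rho$ with $\Gamma\ge2\bar C+2$.

Since $G\le C(\lambda,\rho)(A+|z|^2)$, we can finally choose $R$ so that $G/R\le\frac12\varepsilon\gamma A+\frac14\varepsilon\lambda|z|^2$. Then
$$
b\le\bar C-\frac{\Gamma N}{R+N}-X-\tfrac12\varepsilon\gamma A-\tfrac14\varepsilon\lambda|z|^2 .
$$
If $N\ge R$, then $b\le-1$. If $N<R$ and $V$ is large, then $X+A+|z|^2$ is large, and again $b\le-1$. As $b\le\bar C$ always,
$$
dV^r\le(C-V^r)\,dt+rV^r\,dU,\qquad1\le r\le3p. \tag{2.6}
$$

**Step 3: polynomial bounds.** Applying (2.6) to $e^tV^{3p}$, with localization and Fatou's lemma, gives $\sup_t\mathbb EV_t^{3p}\le C$. Since $L\le CV$, the moment bound follows.

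With $r=1$, (2.6) gives $\int_0^nV\,dt\le Cn+\int_0^nV\,dU$. We have $V^2d\langle U\rangle\le CV^3dt$, so the Burkholder–Davis–Gundy inequality yields
$$
\mathbb E\Big|\int_0^nV\,dU\Big|^{2p}\le C\,\mathbb E\Big(\int_0^nV^3dt\Big)^p\le Cn^p .
$$
The stochastic integral therefore exceeds $n$ with probability at most $Cn^{-p}$.

**Step 4: the fractional case.** Take an even $q\ge\max(4,24/\alpha)$. Put $\beta=4/(4+q)$, $a=A_q^{1/2}$ and $\eta=\|u\|_3/a$. Interpolating $\nabla u$ between $L^q$ and $C^{1/2}$ gives
$$L\le C\|\omega\|_{L^q}^{1-\beta}\|u\|_3^\beta\le Ca\eta^\beta .$$
Sobolev interpolation gives $\|u\|_{3+\alpha/2}^2\ge\|u\|_3^2(\|u\|_3/\|u\|)^{\alpha/3}$, and $\|u\|\le Ca$. Treating $\|u\|_3\ge1$ and $\|u\|_3<1$ separately, we get $D_3\ge c\eta^{\alpha/3}-c$.

Since $2\beta\le\alpha/3$, Young's inequality gives $(C_3+1)L\le D_3+CA_q$, where $C_3$ is the constant in (2.5) for $s=3$. Now (2.5) and (2.4) imply
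$$
\int_0^nL\,dt\le C\int_0^nA_q\,dt+M'_n,\qquad \gamma\int_0^nA_q\,dt\le Cn+M_n-c\langle M\rangle_n .
$$
The exponential martingale inequality gives $\mathbb P(M_n-c\langle M\rangle_n>n)\le e^{-2cn}$. It applies in the same way to $M'$, for which $\langle M'\rangle_n\le Cn$. This proves the exponential bound. ∎

From now on fix $p\ge2$. We call a sequence of events *negligible* if their probabilities are $O(n^{-p})$ uniformly in $\nu$. In the fractional case we require $O(e^{-cn})$ for some $c>0$ instead.

**Proposition 2.4.** For every integer $s\ge3$ and every $\vartheta>0$, there is $R$ such that the events
$$\#\{0\le k\le n:\|u_k\|_s>R\}>\vartheta n$$
are negligible.

*Proof.* In the notation of (2.5), let
$$
Z_k=C_s\int_k^{k+1}(1+L)\,dt+\operatorname*{osc}_{[k,k+1]}M' .
$$
The oscillations have bounded conditional exponential moments, because $d\langle M'\rangle\le C_sdt$. With Proposition 2.3, this gives $\Upsilon'$ such that the events $\sum_{k<n}Z_k>\Upsilon'n$ are negligible. By (2.5),
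$$
\int_0^nD_s\,dt\le\sum_{k<n}Z_k,\qquad Y_s(k+1)\le Y_s(t)+Z_k\quad(k\le t\le k+1). \tag{2.7}
$$

Put $\Gamma=4\Upsilon'/\vartheta$, and choose $n_0$ such that $m\ge\Gamma$ at all frequencies larger than $n_0$. Then
$$\langle\Lambda u,u\rangle_s\ge\Gamma(\|u\|_s^2-n_0^{2s}\|u\|^2),\qquad\|u\|\le2\pi L.$$
Hence there is $R_1$ such that $L\le\Gamma$ and $\|u\|_s>R_1$ imply $D_s\ge\Gamma/2$. Consequently
$$
\mathbf 1_{\{\|u\|_s>R_1\}}\le(2D_s+L)/\Gamma .
$$

Define $R$ by $\log(1+R^2)=\log(1+R_1^2)+\Gamma$. If $\|u_{k+1}\|_s>R$, then by (2.7) either $Z_k>\Gamma$, or $\|u_t\|_s>R_1$ on all of $[k,k+1]$. The number of such $k<n$ is therefore at most
$$\frac1\Gamma\sum_{k<n}Z_k+\frac1\Gamma\int_0^n(2D_s+L)\,dt\le\frac4\Gamma\sum_{k<n}Z_k .$$
Outside negligible events this is at most $\vartheta n$. Since $u_0=0$, the proof is complete. ∎

### 2.3 Well-posedness and the Markov property

*Proof of Proposition 1.3.* The classical theory [23, 18] applies, because $\Lambda_\nu$ is nonnegative in every $H^s$ and obeys the maximum principle. We recall the steps. The field $w=u-QW$ solves
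$$
\partial_tw+B(u,u)+\Lambda_\nu w=-\Lambda_\nu QW .
$$
For smooth data, $\operatorname{curl}w$ satisfies the equation of Lemma 2.2 with $\|F\|_{L^\infty}\le C|W|(1+\|\omega\|_{L^\infty})$. This bounds $\|\omega\|_{L^\infty}$ on $[0,T]$. Estimate (2.2) and the inequality
$$\|\nabla w\|_{L^\infty}\le C(1+\|\operatorname{curl}w\|_{L^\infty})\log(e+\|w\|_3)$$
then give global smooth solutions and the bound in (a).

For data in $\mathcal Y_r$ and bounded $W$, the fields $w$ are bounded in $L^\infty H^1$, and $\partial_tw$ is bounded in $L^\infty H^{-1}$. So they are precompact in $C([0,T];H)$, and existence follows by approximation.

Let $u,u'$ be solutions driven by $W$ and $W+h$, with $\dot h\in L^2$. Their difference $v=u'-u$ lies in $L^\infty H^1$ and has $\partial_tv\in L^2H^{-1}$. Therefore
$$
\tfrac12\tfrac d{dt}\|v\|^2+\langle\Lambda_\nu v,v\rangle+\langle B(v,u),v\rangle=\langle Q\dot h,v\rangle . \tag{2.8}
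$$
For $h=0$, Yudovich's argument with $\|\nabla u\|_{L^q}\le Cq\|\omega\|_{L^\infty}$ gives uniqueness. Compactness and uniqueness give (b). ∎

Uniqueness implies the cocycle property, and hence the Markov property. If $u$ is Lipschitz in $x$, then (2.8) gives
$$
\|v_t\|\le\exp\Big(\int_s^tL_r\,dr\Big)\Big(\|v_s\|+\int_s^t\|Q\dot h\|\,dr\Big). \tag{2.9}
$$
No norm of $u'$ appears in this estimate.

### 2.4 Elements of Malliavin calculus

Let $\Omega$ be the space of continuous paths $[0,1]\to\mathbb R^d$ vanishing at $0$. Let $\mathcal H=\{h\in\Omega:\dot h\in L^2\}$. For $u_0\in H^3$ and $W\in\Omega$, put $u=\Phi^\nu(u_0,W)$ and $\mathcal B_t=\Lambda_\nu+\widetilde B(u_t,\cdot)$.

For initial data in $H$ and $f\in L^1H$, the equation $\partial_t\xi+\mathcal B_t\xi=f$ has a unique weak solution in $L^\infty H$, and this solution is continuous in $H$. Existence follows from the energy estimate. Uniqueness and continuity follow by mollification and Friedrichs' commutator lemma, since $u$ is Lipschitz in $x$.

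Denote the solution operator by $J_{s,t}$, and define
$$
\mathcal Ah=\int_0^1J_{t,1}Q\dot h_t\,dt,\qquad \mathcal M=\mathcal A\mathcal A^*.
$$
The operator $\mathcal M$ is the Malliavin matrix. The next lemma allows rough perturbations of the initial state.

**Lemma 2.5.** Suppose that $\nu_n\to\nu$, that $W^n\to W$ in $\Omega$, and that $u_0^n\to u_0$ in $H$ with $\sup_n\|u_0^n\|_3<\infty$. Let $\xi_n\rightharpoonup\xi$ in $H$ and $0\ne\delta_n\to0$, with $u_0^n+\delta_n\xi_n\in\mathcal Y$. Then, for $h\in\mathcal H$,
$$
\frac{\Phi_1^{\nu_n}(u_0^n+\delta_n\xi_n,W^n+\delta_nh)-\Phi_1^{\nu_n}(u_0^n,W^n)}{\delta_n}\longrightarrow J_{0,1}\xi+\mathcal Ah\quad\text{strongly in }H .
$$

*Proof.* By Proposition 1.3 and interpolation, $u^n=\Phi^{\nu_n}(u_0^n,W^n)$ converges to $u$ in $C([0,1];C^1)$. The difference quotient $v^n_t$ at time $t$ solves
$$
\partial_tv^n+\Lambda_{\nu_n}v^n+\widetilde B(u^n,v^n)+\delta_nB(v^n,v^n)=Q\dot h,\qquad v_0^n=\xi_n .
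$$
By (2.8), both $\sup_t\|v_t^n\|$ and $\int_0^1\langle\Lambda v^n,v^n\rangle dt$ are bounded. The equation then bounds $\partial_tv^n$ in $L^2H^{-3}$, so $(v^n)$ is precompact in $C([0,1];H^{-1})$.

Every limit point solves the linear equation with datum $\xi$ and forcing $Q\dot h$. Thus $v^n$ converges to the unique solution $v$ of that problem, and $v_1^n\rightharpoonup v_1=J_{0,1}\xi+\mathcal Ah$.

Since $m(k)\to\infty$, the high modes of $v^n$ are uniformly small in $L^2(0,1;H)$. Hence $v^n\to v$ in that space. Every subsequence therefore has a further subsequence along which $v^n_t\to v_t$ in $H$ for almost every $t$. For such $t$, (2.9) gives
$$
\limsup_n\|v_1^n\|\le e^{C(1-t)}\Big(\|v_t\|+\int_t^1\|Q\dot h\|\,dr\Big).
$$
Letting $t\to1$ yields $\limsup_n\|v_1^n\|\le\|v_1\|$, so the convergence is strong. ∎

## 3 The invertibility of the Malliavin matrix

Let $\Omega_*$ be the Borel set of $W\in\Omega$ such that, for every rational $t\in[0,1)$, every point of $\mathbb R^d$ is a limit point of the sequence
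$$2^{n/2}\big(W(t+2^{-n})-W(t)\big).$$
Each term of this sequence is a standard Gaussian vector. So the sequence visits a given open ball infinitely often with positive probability, and with probability one by Blumenthal's zero-one law. Hence $\Omega_*$ has full Wiener measure.

**Proposition 3.1.** For every $W\in\Omega_*$, $u_0\in H^3$ and $\nu\in[0,1]$, the operator $\mathcal M$ is injective. Equivalently, $\mathcal A$ has dense range in $H$.

*Proof.* Let $\phi\in H$ and $\phi_t=J_{t,1}^*\phi$. Suppose that $b$ is bounded in $H^2$ and Lipschitz in time with values in $H$. Duhamel's formula for $b$ gives
$$
\langle\phi,b_1\rangle-\langle\phi_t,b_t\rangle=\int_t^1\langle\phi_r,\dot b_r+\mathcal B_rb_r\rangle\,dr . \tag{3.1}
$$
In particular, $t\mapsto\langle\phi_t,b_t\rangle$ is Lipschitz.

Assume $\langle\mathcal M\phi,\phi\rangle=\sum_j\int_0^1\langle\phi_t,g_j\rangle^2dt=0$. Then $\phi_t\perp E_0$ for all $t$. Suppose inductively that $\phi_t\perp E_n$ for all $t$, and fix $b\in E_n$, which is a smooth field.

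By (3.1), $\langle\phi_t,\mathcal B_tb\rangle=0$ for almost every $t$. Writing $u=w+QW$, this becomes
$$
a_0(t)+\sum_{j=1}^da_j(t)W^j(t)=0, \tag{3.2}
$$
where
$$a_0=\langle\phi_t,\Lambda_\nu b+\widetilde B(w_t,b)\rangle,\qquad a_j=\langle\phi_t,\widetilde B(g_j,b)\rangle .$$
The field $w$ is bounded in $H^3$, and $\partial_tw=-B(u,u)-\Lambda_\nu u$ is bounded in $H^1$. By (3.1), all the coefficients $a_0,\dots,a_d$ are Lipschitz. So (3.2) holds for every $t$, and
$$
\sum_{j=1}^da_j(t)\big(W^j(t+2^{-n})-W^j(t)\big)=O(2^{-n}).
$$
Multiply by $2^{n/2}$ and use $W\in\Omega_*$. We get $a_j(t)=0$ for $j\ge1$ at rational $t$, and then at all $t$ by continuity. Thus $\phi_t\perp E_{n+1}$.

Taking $t=1$ and using Condition 1.2, we conclude that $\phi=0$. ∎

## 4 Proof of Proposition 1.5

We run an auxiliary solution $u$ from rest. Whenever it lies in a fixed ball of $H^3$, we shift the noise of a nearby solution so as to contract their distance. On trajectories with $\int_0^nL\le\Upsilon n$, these contractions outweigh all the expansion. The cut-offs below multiply probabilities of choosing deterministic shifts, so no Skorokhod integral is needed.

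### 4.1 The choice of the shift

**Lemma 4.1.** Let $R>0$ and $\varepsilon\in(0,1)$, and let $\mathcal K\subset\Omega_*$ be compact. There are $\delta_0,C_*>0$ with the following property. Suppose that $\nu\in[0,1]$, $\|u_0\|_3\le R$, $u_0'\in\mathcal Y$ and $\delta:=\|u_0'-u_0\|\le\delta_0$. Then there are standard Brownian motions $W,W'$ on $[0,1]$ and an event $\mathcal E$ with $\mathbb P(\mathcal E)\le C_*\delta$ such that, outside $\mathcal E$,
$$
\|\Phi^\nu_1(u_0',W')-\Phi^\nu_1(u_0,W)\|\le
\begin{cases}
\varepsilon\delta,&W\in\mathcal K,\\
\delta\exp\int_0^1L\,dt,&W\notin\mathcal K .
\end{cases}
$$
Here $L$ refers to $\Phi^\nu(u_0,W)$. The conditional law of $(W',\mathbf 1_{\mathcal E})$ given $W$ is Borel in $(u_0,u_0',W)$.

*Proof.* If $\delta=0$, take $W'=W$. Assume from now on that $\delta>0$.

Let $\mathcal X$ be the set of $x=(\nu,u_0,\xi,W)$ with $\nu\in[0,1]$, $\|u_0\|_3\le R$, $\|\xi\|\le1$ and $W\in\Omega$. Give it the product metric, using the $H$ distance for $u_0$, the $H^{-1}$ distance for $\xi$ and the uniform distance for $W$. The subset $\mathcal X_0$ on which $W\in\mathcal K$ is compact.

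For $x\in\mathcal X_0$, Proposition 3.1 provides $h_x\in\mathcal H$ with $\|J_{0,1}\xi+\mathcal Ah_x\|<\varepsilon$. By Lemma 2.5, there is $r_x\in(0,1)$ such that
$$
\|\Phi^{\bar\nu}_1(\bar u_0+\delta\bar\xi,\bar W+\delta h_x)-\Phi^{\bar\nu}_1(\bar u_0,\bar W)\|\le\varepsilon\delta \tag{4.1}
$$
whenever $(\bar\nu,\bar u_0,\bar\xi,\bar W)\in\mathcal X$ is within $r_x$ of $x$, $0<\delta\le r_x$ and $\bar u_0+\delta\bar\xi\in\mathcal Y$. Indeed, a sequence of counterexamples would contradict that lemma.

Cover $\mathcal X_0$ by finitely many balls with centres $x_i$ and radii $r_{x_i}/2$, $1\le i\le I$. Put $h_i=h_{x_i}$, $h_0=0$ and $\delta_0=\min_ir_{x_i}$. Let $\psi_i:\mathcal X\to[0,1]$ be Lipschitz, equal to $1$ on the $i$-th ball and to $0$ outside the ball of twice its radius. Set
$$
\chi_i=\psi_i\prod_{j<i}(1-\psi_j),\qquad\chi_0=\prod_{j\le I}(1-\psi_j).
$$
These functions are Lipschitz and sum to $1$, and $\chi_0=0$ on $\mathcal X_0$.

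Now fix $\nu,u_0,u_0'$ and $\xi=(u_0'-u_0)/\delta$, and regard $\chi_i$ as a function of $W$. Sample $W$, choose the index $i$ with probability $\chi_i(W)$, and put $\widetilde W=W+\delta h_i$. The asserted bound holds with $\widetilde W$ in place of $W'$. This follows from (4.1) if $i\ge1$, and from (2.9) if $i=0$, which can happen only when $W\notin\mathcal K$.

By the Cameron–Martin theorem, the law of $\widetilde W$ has density
$$
\varrho(w)=\sum_{i=0}^I\chi_i(w-\delta h_i)\,e_i(w),\qquad e_i(w)=\exp\Big(\delta\int_0^1\dot h_i\cdot dw-\frac{\delta^2}2\int_0^1|\dot h_i|^2dt\Big),
$$
with respect to Wiener measure. We have $\mathbb Ee_i=1$ and $\mathbb E|e_i-1|\le C\delta$. Therefore
$$
\mathbb E|\varrho(W)-1|\le\sum_i\Big(\delta\operatorname{Lip}(\chi_i)\sup|h_i|+\mathbb E|e_i-1|\Big)\le C_*\delta .
$$

Given $\widetilde W$, set $W'=\widetilde W$ with probability $\min(1,1/\varrho(\widetilde W))$. Otherwise declare that $\mathcal E$ occurs, and draw $W'$ from the normalized density $(1-\varrho)_+$. Then $W'$ has density $\min(\varrho,1)+(1-\varrho)_+=1$, and $\mathbb P(\mathcal E)\le C_*\delta$. The formulas show the Borel dependence. ∎

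### 4.2 The localization

Let $u=\Phi^\nu(0,W)$, and let $W^{(k)}=W(k+\cdot)-W(k)\in\Omega$. We make the following choices, none of which depends on $\nu$:

- $\Upsilon$ is given by Proposition 2.3;
- $R$ is given by Proposition 2.4 with $s=3$ and $\vartheta=1/4$;
- $\mathcal K\subset\Omega_*$ is a compact set of Wiener measure at least $7/8$.

Call step $k$ *good* if $\|u_k\|_3\le R$ and $W^{(k)}\in\mathcal K$. Define
$$
G_n=\Big\{\int_0^nL\,dt\le\Upsilon n\Big\}\cap\{\text{at least }n/2\text{ of the steps }0,\dots,n-1\text{ are good}\}.
$$
By Hoeffding's inequality, the probability that more than $n/4$ of the first $n$ blocks lie outside $\mathcal K$ is at most $e^{-n/32}$. With Propositions 2.3 and 2.4, this shows that the events $G_n^c$ are negligible.

Only now do we choose the contraction factor, $\varepsilon=e^{-2(\Upsilon+1)}$. Lemma 4.1 gives $\delta_0$ and $C_*$. Put
$$\delta_1=\min\{\delta_0,\ 1/2,\ 1/(32C_*)\}.$$

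### 4.3 A proof of Proposition 1.5

Let $\|u_0'\|,\|u_0''\|\le\delta\le\delta_1$. We construct $(u_k,u_k',u_k'')$ and $\sigma$ recursively. At each step, draw a fresh Brownian block $W^{(k)}$ for $u$.

If $k<\sigma$ and $\|u_k\|_3\le R$, draw the blocks for $u'$ and $u''$ by applying Lemma 4.1 to $(u_k,u_k')$ and to $(u_k,u_k'')$, independently given $W^{(k)}$. In all other cases, use $W^{(k)}$ for all three solutions. Given the past, each block is a Brownian motion, so $(u',u'')$ is a coupling.

Put $d_n=\max(\|u_n'-u_n\|,\|u_n''-u_n\|)$. Let $\sigma$ be the first $n\ge1$ such that either $d_n>\delta_1e^{-n}$, or one of the two exceptional events $\mathcal E$ occurs in step $n-1$. For $n<\sigma$ we have $d_n\le\delta_0$, so the construction is legitimate. We also have $\|u_n'-u_n''\|\le2d_n\le e^{-n}$.

The probability that $\sigma=n$ and an exceptional event occurs in step $n-1$ is at most $2C_*\delta_1e^{-(n-1)}$. The sum of these bounds is less than $1/8$.

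Suppose that $\sigma=n$ with no exceptional event. Then Lemma 4.1 and (2.9) give
$$
\delta_1e^{-n}<d_n\le\delta\exp\Big(\int_0^nL\,dt\Big)\,\varepsilon^{\#\{\text{good steps before }n\}}. \tag{4.2}
$$
On $G_n$ the right side is at most $\delta e^{-n}$, so (4.2) cannot hold there. Hence
$$
\mathbb P(\sigma=n)\le2C_*\delta_1e^{-(n-1)}+\mathbb P(G_n^c),
$$
which is the required tail bound.

Since $p\ge2$, there is $n_1$ with $\sum_{n>n_1}\mathbb P(G_n^c)\le1/8$. If (4.2) holds for some $n\le n_1$, then
$$\int_0^{n_1}L\,dt>\log(\delta_1/\delta)-n_1.$$
Because $\sup_t\mathbb EL_t\le C$, this has probability at most $1/8$ once $\delta$ is small enough, uniformly in $\nu$. Adding the three contributions gives $\mathbb P(\sigma<\infty)\le3/8$. ∎

## 5 Proof of Irreducibility

*Proof of Proposition 1.6.* Put $\mathcal V_t=1+\|u_t'\|^2+\|u_t''\|^2$. By (1.3), there is $b$ such that $\mathbb E\mathcal V_T\le e^{-2\gamma}\mathcal V_0+b$ for all $T\ge1$. Choose $\beta<1$ and $R$ so that the right side is at most $\beta\mathcal V_0$ when $\mathcal V_0>R$.

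Let $u$ be either solution and $w=u-QW$. On the event $\sup_{[0,T]}|W|\le\eta\le1$,
$$
\tfrac12\tfrac d{dt}\|w\|^2=-\langle\Lambda_\nu w,w\rangle-\langle B(u,QW)+\Lambda_\nu QW,w\rangle\le-\gamma\|w\|^2+C\eta(1+\|w\|)\|w\| .
$$
For small $\eta$, this gives $\|w_T\|^2\le e^{-\gamma T}\|u_0\|^2+C\eta^2$. Choose the integer $T$ large and $\eta$ small. Then, whenever $\mathcal V_0\le R$, both solutions have norm at most $\delta$ at time $T$ on this event. Its probability $p_0>0$ does not depend on $\nu$.

Let $K=2(R+b)/p_0$, and let $\mathcal N$ be the event that at least one of the two norms exceeds $\delta$ at time $T$. Then
$$
\mathbb E[(K+\mathcal V_T);\mathcal N]\le
\begin{cases}
K(1-p_0/2),&\mathcal V_0\le R,\\
K+\beta\mathcal V_0,&\mathcal V_0>R .
\end{cases}
$$
In both cases the right side is at most $\beta'(K+\mathcal V_0)$ for a fixed $\beta'<1$. Iterating with the Markov property gives $\mathbb P(\tau>jT)\le C(\beta')^j\mathcal V_0$. Hence $\mathbb Ee^{2c\tau}\le C\mathcal V_0$ for small $c$, and Jensen's inequality completes the proof. ∎

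## Appendix A Existence of an invariant measure

Let $\bar\mu_T=T^{-1}\int_0^TP_t^\nu(0,\cdot)\,dt$. Proposition 2.3 gives $\bar\mu_T(\mathcal Y_r)\ge1-C/r$. Since $\mathcal Y_r$ is compact, a subsequence converges weakly in $H$ to a measure $\mu$ with $\mu(\mathcal Y_r)\ge1-C/r$. Thus $\mu(\mathcal Y)=1$, and (1.3) gives $\int\|u\|^2d\mu\le C$.

Let $f\in C_b(H)$. By Proposition 1.3(b), $P_s^\nu f$ is continuous on $\mathcal Y_r$. By Tietze's theorem, its restriction to $\mathcal Y_r$ extends to a continuous function on $H$ bounded by $\sup|f|$. Replacing $P_s^\nu f$ by this extension changes its integrals against $\bar\mu_T$ and $\mu$ by $O(1/r)$. Hence $\int P_s^\nu f\,d\bar\mu_T\to\int P_s^\nu f\,d\mu$ along the subsequence.

Since $|\int(P^\nu_sf-f)\,d\bar\mu_T|\le2s\sup|f|/T$, the measure $\mu$ is invariant. ∎

## Appendix B Proof of Corollary 1.7

**The dissipation.** Each listed operator equals $\varphi(-\Delta)$ for an unbounded Bernstein function without constant or linear part [22]. That is,
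$$\varphi(s)=\int_0^\infty(1-e^{-st})\,\varsigma(dt),$$
where $\varsigma$ is an infinite measure with $\int\min(t,1)\,\varsigma(dt)<\infty$.

Let $\mathsf p_t$ be the heat kernel of $\mathbb T^2$, and put $\kappa_0=\int\mathsf p_t\,\varsigma(dt)$. Then $\varphi(|k|^2)=\int(1-\cos k\cdot y)\kappa_0(y)\,dy$. Both $\int|y|^2\mathsf p_t$ and, locally uniformly in $y\ne0$, $\mathsf p_t(y)$ are $O(\min(t,1))$. So $\kappa_0$ is even and continuous away from $0$, with $\int|y|^2\kappa_0<\infty$ and $\int\kappa_0=\infty$.

Since the heat kernel is positive, $\kappa_0\ge c_0>0$. Condition 1.1 therefore holds with $\kappa=\kappa_0-c_0$ and $\gamma=4\pi^2c_0$.

**The noise.** This computation is a special case of the one in [8]. Let $\mathbf e_k$ be the complex field with vorticity $e^{ik\cdot x}$. Then
$$
\operatorname{curl}\widetilde B(\mathbf e_k,\mathbf e_l)=(k^\perp\cdot l)(|k|^{-2}-|l|^{-2})\,e^{i(k+l)\cdot x}.
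$$
Let $\mathcal Z$ be the set of $k$ for which $\mathbf e_k$ lies in the complexification of $\bigcup_nE_n$. It is symmetric and contains $(1,0)$ and $(1,1)$. For $k\in\mathcal Z$, the formula shows that

- $k\pm(1,0)\in\mathcal Z$ if $k_2\ne0$ and $|k|\ne1$;
- $k\pm(1,1)\in\mathcal Z$ if $k_1\ne k_2$ and $|k|^2\ne2$.

From $(1,1)$ we reach $(0,1)$ and then $(1,2)$. Horizontal steps give the whole row $k_2=2$, and induction gives every row $k_2\ge2$. Subtracting $(1,1)$ from the points of the row $k_2=2$ other than $(2,2)$ gives the rest of the row $k_2=1$. Subtracting $(1,1)$ from $(j+1,1)$ gives $(j,0)$ for all $j\ge1$. By symmetry, $\mathcal Z=\mathbb Z^2\setminus\{0\}$, and Condition 1.2 holds. ∎
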